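\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{fact}[teo]{Fact}
\newtheorem{cla}[teo]{Claim}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\up}{\mathbin{\upharpoonright}}
\newcommand{\conc}{{}^\frown}
\newcommand{\rel}{\mathrel{R}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\MA}{\mathrm{MA}_{\aleph_1}}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\BPFA}{\mathrm{BPFA}}
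\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title[Five element basis without large cardinals]{The five element basis theorem without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the existence of a five element basis for the uncountable linear orders is consistent relative to $\ZFC$ alone. Over any model of $\CH$ and $2^{\aleph_1}=\aleph_2$, such a basis can be obtained by a proper forcing which preserves all cardinals. The best previous upper bound on the consistency strength, due to Krueger and Moore, was an inaccessible cardinal.
\end{abstract}

\maketitle

\section*{Introduction}

Moore's five element basis theorem \cite{Mo06} says that, under $\PFA$, every uncountable linear order has a suborder isomorphic to one of $X$, $\omega_1$, $\omega_1^*$, $C$, $C^*$. Here $X$ may be any set of $\aleph_1$ reals and $C$ any Countryman line.\footnote{An uncountable linear order $C$ is \emph{Countryman} if $C\times C$, ordered coordinatewise, can be covered by countably many chains. Shelah \cite{Sh76} constructed such orders in $\ZFC$.} The theorem rests on the isomorphism theorems of Baumgartner \cite{Ba73} for sets of reals and of Abraham and Shelah \cite{AS} for Aronszajn trees, neither of which has large cardinal strength, and on the \emph{Coloring Axiom for Trees}, $\CAT$. This axiom asks for a normal Aronszajn tree $T$ with the following property.
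\begin{quote}
However $T$ is split into two pieces, one of the pieces contains all the meets of pairs of distinct nodes from some uncountable antichain.
\end{quote}

All previous consistency proofs for $\CAT$ use large cardinals. Moore's model came from a supercompact cardinal. K\"onig, Larson, Moore and Veli\v{c}kovi\'c \cite{KLMV} brought the assumption below a Mahlo cardinal by isolating a saturation principle $\varphi$ for Aronszajn trees. Veli\v{c}kovi\'c and Venturi \cite{VV} gave a short proof of $\CAT$ from $\BPFA$ and $\varphi$, and raised again the question whether large cardinals are needed at all. Krueger and Moore \cite{KM} then showed that $\BPFA$ alone implies the five element basis theorem, and that an inaccessible cardinal suffices for its consistency. They also showed that $\varphi$ is equiconsistent with an inaccessible cardinal. Whether the basis theorem itself has large cardinal strength remained open; see, for instance, the introduction of \cite{Po}.

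We show here that it does not. Our main result, Theorem~\ref{main}, gives the following.
\begin{quote}
If $\CH$ holds and $2^{\aleph_1}=\aleph_2$, then some proper $\aleph_2$-c.c.\ poset forces $\MA$, $\CAT$, and that $X,\omega_1,\omega_1^*,C,C^*$ is a basis for the uncountable linear orders, for all $X$ and $C$ as above.
\end{quote}
Thus the five element basis theorem is equiconsistent with $\ZFC$. Since cardinals are preserved, it is also consistent with the existence of a Kurepa tree, and so it implies neither $\varphi$ nor the saturation of Aronszajn trees.

Our forcing descends from Moore's poset $\partial^*(K)$. The idea that a countable model accepts or rejects a finite set of nodes is taken from \cite{Mo06}. The role of Lemma~\ref{mainlemma} and the plan of the properness proof follow \cite{VV}. To get the chain condition we use Todorcevic's matrices of models \cite{To85} and Shelah's properness isomorphism condition \cite{Sh98}. What is new is the definition of rejection. It refers to a maximal family $\I$ of sets which are jointly small in a Ramsey-theoretic sense. The maximality of $\I$ takes the place of both Martin's Axiom and $\varphi$ in the argument of \cite{VV}, so the forcing can be used in a model of $\CH$ with no preparation. The proof does not need the tree to be coherent.

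In \S1 we formulate a version of $\CAT$ for graphs and collect the results we quote. In \S2 we introduce $\I$ and prove the main combinatorial lemma. The forcing is defined and analyzed in \S3, and iterated in \S4.

\section{Graphs on Aronszajn trees}

An \emph{A-tree} is a tree of height $\omega_1$ whose levels and chains are countable. We always assume that distinct nodes of the same limit height have distinct sets of predecessors. We write $\Ht(t)$ for the height of $t$, $T_\alpha$ for the $\alpha$-th level of $T$, and $T_{<\alpha}$ for the union of the earlier levels. If $\xi\le\Ht(t)$, then $t\up\xi$ is the node of height $\xi$ which is $\le t$. For $X\subseteq T$ we put
\[
\pi_\xi(X)=\{t\up\xi : t\in X,\ \Ht(t)\ge\xi\}.
\]
An A-tree is \emph{special} if it is a countable union of antichains. It is \emph{normal} if it has a root and each node has infinitely many extensions on each higher level. Two A-trees $S$ and $T$ are \emph{club isomorphic} if, for some club $E\subseteq\omega_1$, the trees $S\up E=\bigcup_{\alpha\in E}S_\alpha$ and $T\up E$ are isomorphic.

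\begin{defi}
A \emph{tree graph} on $T$ is a symmetric relation $R$ on $T$ such that:
\begin{enumerate}
\item if $s\rel t$, then $s$ and $t$ are incomparable;
\item if $s$ and $t$ are incomparable, $s\le s'$ and $t\le t'$, then $s\rel t$ iff $s'\rel t'$.
\end{enumerate}
A subset of $T$ is a \emph{clique} if any two distinct members are related, and \emph{independent} if no two members are.
\end{defi}

We will force the following statement, whose form is borrowed from Todorcevic's Open Coloring Axiom.
\begin{description}
\item[$\CAT^+$] If $R$ is a tree graph on an A-tree $T$, then either there is an uncountable clique, or $T$ is a countable union of independent sets.
\end{description}
If $T$ is special, either alternative yields an uncountable antichain which is a clique or is independent. Given a normal $T$ and $K\subseteq T$, the incomparable pairs whose meet lies in $K$ form a tree graph. Hence $\CAT^+$ implies $\CAT$.

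A set of reals is \emph{$\aleph_1$-dense} if it has exactly $\aleph_1$ points in each nonempty open interval. We use the following known results.

\begin{fact}\label{known}
\leavevmode
\begin{enumerate}
\item {\rm (\cite{Ba73})} Assume $\CH$. Any two $\aleph_1$-dense sets of reals can be made order isomorphic by a c.c.c.\ poset of size $\aleph_1$.
\item {\rm (\cite{AS})} Any two normal A-trees can be made club isomorphic by a proper poset of size $\aleph_1$.
\item {\rm (\cite{BMR})} Under $\MA$, every A-tree is special.
\item {\rm (\cite[Theorem 2.1.12]{To07}, \cite{Mo09})} Under $\MA$, every Countryman line embeds into each of its uncountable suborders.
\qed
\end{enumerate}
\end{fact}

Regarding (4), see also \cite[Remark 4.4]{MT}. We do not use the stronger assertion about Countryman lines under $\MA$ which is refuted in \cite{MT} and \cite{Po}. The next proposition is a variant of the reduction due to Abraham and Shelah \cite{AS}.

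\begin{prop}\label{reduction}
Assume $\MA$ and $\CAT^+$. Assume also that any two $\aleph_1$-dense sets of reals are isomorphic and that any two normal A-trees are club isomorphic. Let $X$ be a set of $\aleph_1$ reals and $C$ a Countryman line. Then every uncountable linear order contains a copy of $X$, $\omega_1$, $\omega_1^*$, $C$ or $C^*$.
\end{prop}

\begin{proof}
The set $X$ is contained in an $\aleph_1$-dense set, and every uncountable set of reals contains an order isomorphic copy of an $\aleph_1$-dense set. So we need only consider an \emph{Aronszajn line} $L$, that is, an uncountable linear order containing no copy of $\omega_1$, of $\omega_1^*$, or of an uncountable set of reals. Countryman lines are Aronszajn.

Every partition tree of an Aronszajn line is an A-tree (see \cite{To84}). Take one for $L$, keep only its uncountable intervals, and restrict to a suitable club of levels. This gives a normal A-tree $S$ of nonempty convex subsets of $L$, ordered by reverse inclusion, in which incomparable nodes are disjoint. Let $S'$ be obtained from $C$ in the same way, and fix a club $E$ and an isomorphism $f:S\up E\to S'\up E$.

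For incomparable $s,t\in S\up E$, put $s\rel t$ if $s,t$ are ordered in $L$ in the same way as $f(s),f(t)$ are ordered in $C$. This is a tree graph on the special A-tree $S\up E$, so there is an uncountable antichain $Y$ which is a clique or is independent. For $s\in Y$ pick $x_s\in s$ and $y_s\in f(s)$. The map $y_s\mapsto x_s$ is an increasing or a decreasing injection of an uncountable subset of $C$ into $L$. By Fact~\ref{known}(4), $L$ contains $C$ or $C^*$.
\end{proof}

Finally, we recall Shelah's condition for preserving the $\aleph_2$-c.c.

\begin{defi}\label{pic}
A poset $\mathcal P$ has the \emph{$\aleph_2$-p.i.c.}\ if the following holds for all sufficiently large regular $\theta$ and every well ordering $\lhd$ of $H(\theta)$. Suppose that $M_0^*,M_1^*\prec(H(\theta),\in,\lhd)$ are countable and contain $\mathcal P$, and that $h:M_0^*\to M_1^*$ is an isomorphism which is the identity on $M_0^*\cap M_1^*$. Suppose that there are $\alpha<\beta<\omega_2$ with $\alpha\in M_0^*$, $h(\alpha)=\beta$, $M_0^*\cap\omega_2\subseteq\beta$ and $M_0^*\cap\alpha=M_1^*\cap\beta$. Then for each $p\in\mathcal P\cap M_0^*$ there is $q\le p,h(p)$ which is generic for both models and forces, for every $r\in\mathcal P\cap M_0^*$, that $r\in\dot G$ iff $h(r)\in\dot G$.
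\end{defi}

\begin{fact}[{\cite[Chapter VIII, \S2]{Sh98}}]\label{iteration}
Assume $\CH$.
\begin{enumerate}
\item Every proper poset of size at most $\aleph_1$ has the $\aleph_2$-p.i.c.
\item Let $(\mathcal P_\alpha,\dot{\mathcal Q}_\beta:\alpha\le\omega_2,\beta<\omega_2)$ be a countable support iteration whose iterands are forced to be proper and to have the $\aleph_2$-p.i.c. Then each $\mathcal P_\alpha$ is proper and $\aleph_2$-c.c., and $\mathcal P_\alpha$ forces $\CH$ for $\alpha<\omega_2$.
\qed
\end{enumerate}
\end{fact}

\section{Thin families and rejection}

Throughout this section and the next, $T$ is a special A-tree whose underlying set is $\omega_1$, and $R$ is a tree graph on $T$. The present section is carried out in $\ZFC$.

An \emph{$n$-tuple} $\sigma$ consists of a countable ordinal $\Ht(\sigma)$ and a sequence $(\sigma(i):i<n)$ of nodes of that height, with repetitions allowed. The set of these nodes is $\ran(\sigma)$, and the set of all $n$-tuples is $T^{(n)}$. We allow $n=0$, so that there is one $0$-tuple of each height. Tuples are restricted and ordered coordinatewise, and $\sigma\conc\tau$ is the concatenation of two tuples of the same height. By a \emph{set of tuples} we mean a subset of some $T^{(n)}$.

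Let $\sigma,\tau\in T^{(n)}$ have different heights. We call them \emph{separated} if $\sigma(i)$ and $\tau(i)$ are incomparable for all $i<n$. We call them \emph{adjacent}, and write $\sigma\sim\tau$, if $\sigma(i)\rel\tau(i)$ for all $i<n$. Tuples of the same height are never adjacent or separated. The following is immediate from the definitions and, for (3), from the fact that $T$ is special.

\begin{fact}\label{tuples}
\leavevmode
\begin{enumerate}
\item Adjacent tuples are separated. If $\sigma,\tau$ are separated, $\sigma\le\sigma'$, $\tau\le\tau'$ and $\Ht(\sigma')\ne\Ht(\tau')$, then $\sigma\sim\tau$ iff $\sigma'\sim\tau'$.
\item If $\sigma\sim\sigma'$ and $\tau\sim\tau'$, where $\Ht(\sigma)=\Ht(\tau)$ and $\Ht(\sigma')=\Ht(\tau')$, then $\sigma\conc\tau\sim\sigma'\conc\tau'$.
\item Any uncountable family of $n$-tuples of distinct heights has an uncountable pairwise separated subfamily.
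\qed
\end{enumerate}
\end{fact}

Now let $Z_0,\dots,Z_{k-1}$ be sets of tuples. Two elements of the Cartesian product $Z_0\times\dots\times Z_{k-1}$ are \emph{adjacent} if their $j$-th entries are adjacent for \emph{at least one} $j<k$. A \emph{clique} in the product is a set of pairwise adjacent elements. Note the contrast with concatenation, where adjacency is required in every coordinate. No element of a product is adjacent to itself.

\begin{defi}
A family of sets of tuples is \emph{thin} if no finite product of its members, repetitions allowed, contains an uncountable clique.
\end{defi}

The empty family is thin, and thinness has finite character. We may therefore fix a maximal thin family $\I$. A finite product of members of $\I$ will be called a \emph{box}. Thus a finite product of boxes is a box, and no box contains an uncountable clique.

\begin{fact}\label{witness}
If $Z$ is a set of tuples and $Z\notin\I$, then there are $k\ge1$, a box $A$, and a sequence
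\[
\bigl((z^\alpha_0,\dots,z^\alpha_{k-1},a^\alpha):\alpha<\omega_1\bigr)
\]
of pairwise adjacent elements of $Z^k\times A$ such that, for each $j<k$, the ordinal $\Ht(z^\alpha_j)$ is greater than $\alpha$ and is strictly increasing in $\alpha$.
\end{fact}

\begin{proof}
By maximality, some $Z^k\times A$ contains an uncountable clique. Shrink the clique so that each of the first $k$ entries is either constant or one-to-one on it. The constant entries never witness adjacency and can be deleted. At least one of the $k$ entries remains, since $A$ has no uncountable clique. There are only countably many tuples of each height, so we can now choose the sequence recursively.
\end{proof}

For $Y\subseteq T^{(n)}$, let $\cl(Y)$ be the set of $\sigma\in T^{(n)}$ such that $\sigma\up\eta$ has an extension in $Y$ for every $\eta<\Ht(\sigma)$.

\begin{fact}\label{closure}
A set of tuples $Z$ belongs to $\I$ in each of the following cases:
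\begin{enumerate}
\item no two elements of $Z$ are adjacent;
\item some map from $Z$ into a member of $\I$ sends adjacent tuples to adjacent tuples;
\item $Z=\cl(Y)$ for some $Y\in\I$.
\end{enumerate}
\end{fact}

\begin{proof}
Otherwise, take a sequence as in Fact~\ref{witness}. In case (1), the $a^\alpha$ form an uncountable clique in $A$. In case (2), applying the map to the $z^\alpha_j$ gives an uncountable clique in a box.

In case (3), choose $y^\alpha_j\in Y$ extending $z^\alpha_j\up\alpha$. Pass to an uncountable set of indices on which, for each $j$, the tuples $z^\alpha_j\up\alpha$ are pairwise separated and the $y^\alpha_j$ have distinct heights. For such indices, $z^\alpha_j\sim z^\beta_j$ implies $y^\alpha_j\sim y^\beta_j$, by two applications of Fact~\ref{tuples}(1). So the box $Y^k\times A$ contains an uncountable clique. Each case is contradictory.
\end{proof}

Let $\E_0$ be the set of countable $N\prec H(\omega_2)$ with $T,R\in N$. For $N\in\E_0$ we call $\delta_N=N\cap\omega_1$ the \emph{level} of $N$. A node or a tuple belongs to $N$ just in case its height is less than $\delta_N$.

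\begin{defi}
A model $N\in\E_0$ \emph{rejects} a tuple $\sigma$ of height $\delta_N$ if $\sigma\in Z$ for some $Z\in\I\cap N$. We let $\Gamma(N)$ be the family of finite $F\subseteq T_{\delta_N}$ such that $N$ rejects no tuple whose range is included in $F$.
\end{defi}

\begin{fact}\label{range}
Let $N\in\E_0$. Then $\emptyset\in\Gamma(N)$. If $\sigma$ has height $\delta_N$, then $\ran(\sigma)\in\Gamma(N)$ iff $N$ does not reject $\sigma$.
\end{fact}

\begin{proof}
A set of $0$-tuples which lies in $N$ and has an element of height $\delta_N$ is an uncountable clique, so it is not in $\I$. This proves the first assertion. For the second, suppose that $\sigma\in T^{(n)}$ and that $Z\in\I\cap N$ contains a tuple $\sigma'\in T^{(m)}$ of height $\delta_N$ with $\ran(\sigma')\subseteq\ran(\sigma)$. Write $\sigma'=\sigma\circ g$, where $g:m\to n$. The set $\{\rho\in T^{(n)}:\rho\circ g\in Z\}$ belongs to $N$, contains $\sigma$, and is in $\I$ by Fact~\ref{closure}(2). So $N$ rejects $\sigma$. The converse is trivial.
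\end{proof}

The next lemma is the analogue for $\I$ of the basic property of acceptance in \cite{Mo06}.

\begin{lemma}\label{split}
Let $N\in\E_0$, and let $\sigma$ be a tuple of height $\delta_N$ which $N$ does not reject. Suppose that $H\in N$ is a set of tuples containing $\sigma\up\eta$ for all sufficiently large $\eta<\delta_N$. Then there is $\rho\in H\cap N$ with $\rho\sim\sigma$.
\end{lemma}

\begin{proof}
Let $H'$ consist of those elements of $H$ which are adjacent to no element of $H$ of smaller height. By parts (1) and (3) of Fact~\ref{closure}, $\cl(H')\in\I\cap N$. Hence $\sigma\notin\cl(H')$, and so $\sigma\up\eta\in H\setminus H'$ for some $\eta<\delta_N$. Take $\rho\in H$ of height less than $\eta$ with $\rho\sim\sigma\up\eta$. Then $\rho\in N$ and $\rho\sim\sigma$.
\end{proof}

\begin{defi}
A \emph{mark} is a triple of the form $(\delta_N,\Gamma(N),F)$, where $N\in\E_0$ and $F\in\Gamma(N)$. We say that $N$ \emph{realizes} this mark. A set $S$ of marks is \emph{large} if every element of $H(\omega_2)$ belongs to some model which realizes a member of $S$.
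\end{defi}

Marks are hereditarily countable, and one mark may be realized by many models. We come to the combinatorial core of the paper.

\begin{lemma}\label{mainlemma}
Let $S$ be a large set of marks and let $m<\omega$. Let $Z_m(S)$ be the set of all $\tau\in T^{(m)}$ such that
\[
F\cup\ran(\tau\up\gamma)\notin\Gamma\quad\text{for every }(\gamma,\Gamma,F)\in S\text{ with }\gamma<\Ht(\tau).
\]
Then $Z_m(S)\in\I$.
\end{lemma}

\begin{proof}
Suppose not. Let
\[
c=\bigl((\tau^\alpha_0,\dots,\tau^\alpha_{k-1},a^\alpha):\alpha<\omega_1\bigr)
\]
be a sequence in $Z_m(S)^k\times A$ as in Fact~\ref{witness}. Since $S$ is large, some $N\in\E_0$ with $c\in N$ realizes a mark $(\gamma,\Gamma,F)\in S$. Let $\sigma\in T^{(n)}$ have height $\gamma$ and range $F$. Then $N$ does not reject $\sigma$.

For each $j<k$, the tuple $\tau^\gamma_j$ lies in $Z_m(S)$ and has height greater than $\gamma$. By Fact~\ref{range} there is $B_j\in\I\cap N$ containing $\sigma\conc(\tau^\gamma_j\up\gamma)$. Put
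\[
H=\bigcup_{\alpha<\omega_1}\bigl\{\rho\in T^{(n)}:\Ht(\rho)=\alpha\text{ and }\rho\conc(\tau^\alpha_j\up\alpha)\in B_j\text{ for all }j<k\bigr\}.
\]
Then $H\in N$ and $\sigma\in H$, so $H\notin\I$. A second application of Fact~\ref{witness} gives a box $A'$ and a sequence
\[
\bigl((\rho^\beta_0,\dots,\rho^\beta_{l-1},b^\beta):\beta<\omega_1\bigr)
\]
of pairwise adjacent elements of $H^l\times A'$ such that $\alpha(\beta,i)=\Ht(\rho^\beta_i)$ is strictly increasing in $\beta$, for each $i<l$. Set
\[
\upsilon^\beta_{ij}=\tau^{\alpha(\beta,i)}_j\up\alpha(\beta,i)\qquad(i<l,\ j<k).
\]
By Fact~\ref{tuples}(3), there is an uncountable $J\subseteq\omega_1$ such that, for each $i$ and $j$, the tuples $\upsilon^\beta_{ij}$, $\beta\in J$, are pairwise separated. For $\beta\in J$ let
\[
w^\beta=\Bigl(b^\beta,\ \bigl(a^{\alpha(\beta,i)}\bigr)_{i<l},\ \bigl(\rho^\beta_i\conc\upsilon^\beta_{ij}\bigr)_{i<l,\,j<k}\Bigr).
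\]
By the definition of $H$, all the $w^\beta$ lie in the box $A'\times A^l\times(\prod_{j<k}B_j)^l$. We reach a contradiction by showing that they are pairwise adjacent.

Let $\beta\ne\beta'$ be in $J$. If $b^\beta$ and $b^{\beta'}$ are adjacent, we are done. If not, then $\rho^\beta_i\sim\rho^{\beta'}_i$ for some $i<l$. The ordinals $\alpha=\alpha(\beta,i)$ and $\alpha'=\alpha(\beta',i)$ are distinct. If $a^\alpha$ and $a^{\alpha'}$ are adjacent, we are done again. If not, then $\tau^\alpha_j\sim\tau^{\alpha'}_j$ for some $j<k$. These two tuples extend the separated tuples $\upsilon^\beta_{ij}$ and $\upsilon^{\beta'}_{ij}$, so $\upsilon^\beta_{ij}\sim\upsilon^{\beta'}_{ij}$. By Fact~\ref{tuples}(2),
\[
\rho^\beta_i\conc\upsilon^\beta_{ij}\sim\rho^{\beta'}_i\conc\upsilon^{\beta'}_{ij},
\]
and hence $w^\beta$ and $w^{\beta'}$ are adjacent.
\end{proof}

Which alternative of $\CAT^+$ we force will depend on whether $T^{(1)}$ belongs to $\I$. If it does, a standard argument suffices.

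\begin{lemma}\label{ccc}
If $T^{(1)}\in\I$, then a c.c.c.\ poset of size $\aleph_1$ forces that $T$ is a countable union of independent sets.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the set of finite partial functions from $T$ to $\omega$ which give related nodes different values, ordered by extension. Any node can be added to the domain of any condition, so only the chain condition needs proof.

Let $q_\alpha\in\mathcal Q$ for $\alpha<\omega_1$. For limit $\alpha$, list the nodes of $\dom(q_\alpha)$ of height at least $\alpha$ as $x^\alpha_i$, $i<k_\alpha$. Choose $\xi_\alpha<\alpha$ above the heights of the other nodes of $\dom(q_\alpha)$, and so large that $x^\alpha_i\up\xi_\alpha=x^\alpha_j\up\xi_\alpha$ implies $x^\alpha_i\up\alpha=x^\alpha_j\up\alpha$. By pressing down, there is an uncountable set $J$ of limit ordinals on which $\xi_\alpha=\xi$, $k_\alpha=k$, the function $q_\alpha\up T_{<\alpha}$, the values $q_\alpha(x^\alpha_i)$ and the nodes $x^\alpha_i\up\xi$ are all constant. We may assume that $\dom(q_\alpha)\subseteq T_{<\beta}$ whenever $\alpha<\beta$ are in $J$. Since $(T^{(1)})^k$ is a box, there are $\alpha<\beta$ in $J$ such that $x^\alpha_i$ and $x^\beta_i$ are unrelated for all $i<k$.

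If $q_\alpha\cup q_\beta$ is not a condition, there are $i,j$ with $x^\alpha_i\rel x^\beta_j$ and $q_\alpha(x^\alpha_i)=q_\beta(x^\beta_j)=q_\alpha(x^\alpha_j)$. If $x^\alpha_i\up\xi\ne x^\alpha_j\up\xi$, these two nodes are related, since the second is $x^\beta_j\up\xi$. Then $x^\alpha_i\rel x^\alpha_j$, contrary to $q_\alpha\in\mathcal Q$. If they are equal, then $x^\beta_i\up\beta=x^\beta_j\up\beta$. This node is incomparable with $x^\alpha_i$, and hence related to it. Then $x^\alpha_i\rel x^\beta_i$, contrary to the choice of $\alpha$ and $\beta$.
\end{proof}

\section{The forcing $\partial(R)$}

In this section we assume $\CH$. There are then only $\aleph_1$ marks, so every set of marks, or of finite sequences of marks, belongs to $H(\omega_2)$. Let
\[
\A=(H(\omega_2),\in,T,R,\I,\E_0),
\]
where $T,R$ are constants and $\I,\E_0$ are predicates. The map $N\mapsto\Gamma(N)$ and the property of being large are definable in $\A$. Let $\E$ be the set of countable elementary submodels of $\A$; thus $\E\subseteq\E_0$.

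\begin{lemma}\label{reflect}
Let $M\in\E$ and let $S\in M$ be a set of marks.
\begin{enumerate}
\item If $M$ realizes a member of $S$, then $S$ is large.
\item If $S$ is large and $F\in\Gamma(M)$, then there is $(\gamma,\Gamma,F')\in S\cap M$ such that $F'\cup\pi_\gamma(F)\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, by elementarity, some $a\in M$ belongs to no model realizing a member of $S$. But $M$ is such a model.

(2) Let $\tau\in T^{(m)}$ have height $\delta_M$ and range $F$. By Lemma~\ref{mainlemma}, $Z_m(S)\in\I\cap M$, so $\tau\notin Z_m(S)$. Hence there is $(\gamma,\Gamma,F')\in S$ with $\gamma<\delta_M$ and $F'\cup\pi_\gamma(F)\in\Gamma$. Both $\gamma$ and $\pi_\gamma(F)$ belong to $M$, so by elementarity there is such a mark in $M$.
\end{proof}

Isomorphism between members of $\E$ will mean isomorphism as substructures of $\A$. If $M$ and $M'$ are isomorphic, the isomorphism is unique and we denote it by $\Psi_{M,M'}$.

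\begin{fact}\label{iso}
Let $M,M'\in\E$ be isomorphic and let $\Psi=\Psi_{M,M'}$.
\begin{enumerate}
\item $\Psi$ is the identity on $M\cap H(\omega_1)$, and $\delta_M=\delta_{M'}$.
\item If $N\in\E\cap M$, then $\Psi(N)$ is in $\E$ and is isomorphic to $N$.
\item $\Gamma(M)=\Gamma(M')$.
\end{enumerate}
\end{fact}

\begin{proof}
Part (1) holds because $M\cap H(\omega_1)$ is transitive. In (2), $N$ is countable in $M$, so $N\subseteq M$ and $\Psi(N)$ is the pointwise image of $N$. Since $N\prec M$, we get $\Psi(N)\prec M'\prec\A$.

For (3), suppose that $\sigma$ has height $\delta_M$ and $\sigma\in Z\in\I\cap M$. For each $\eta<\delta_M$, elementarity gives an extension of $\sigma\up\eta$ in $Z\cap M$. By (1), this extension is in $\Psi(Z)$. So $\sigma\in\cl(\Psi(Z))$, and this set is in $\I\cap M'$ by Fact~\ref{closure}(3). Thus $M'$ rejects every tuple that $M$ rejects, and the converse follows by symmetry.
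\end{proof}

For $\M\subseteq\E$ let $\lev(\M)=\{\delta_M:M\in\M\}$. Following \cite{To85}, we call a finite $\M\subseteq\E$ a \emph{matrix} if:
\begin{enumerate}
\item[(M1)] any two members of $\M$ of the same level are isomorphic;
\item[(M2)] whenever $N\in\M$ and $\delta_N<\gamma\in\lev(\M)$, there is $N'\in\M$ of level $\gamma$ with $N\in N'$.
\end{enumerate}
Membership is transitive on $\E$, since $N\in N'$ implies $N\subseteq N'$.

\begin{defi}
A condition in $\partial(R)$ is a pair $p=(X_p,\M_p)$ such that:
\begin{enumerate}
\item $X_p\subseteq T$ is a finite clique of $R$;
\item $\M_p$ is a matrix;
\item $\pi_{\delta_M}(X_p)\in\Gamma(M)$ for every $M\in\M_p$.
\end{enumerate}
We put $q\le p$ if $X_q\supseteq X_p$ and $\M_q\supseteq\M_p$.
\end{defi}

The poset $\partial(R)$ has size at most $2^{\aleph_1}$. By Fact~\ref{iso}(3), it is enough to check requirement (3) for one model of each level. Fix a sufficiently large regular $\theta$, and call a countable $M^*\prec H(\theta)$ \emph{suitable} if $\A\in M^*$. In that case $\partial(R)\in M^*$ and $M^*\cap H(\omega_2)\in\E$.

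\begin{lemma}\label{generic}
Let $M^*$ be suitable and let $M=M^*\cap H(\omega_2)$. Every condition $q$ with $M\in\M_q$ is $(M^*,\partial(R))$-generic.
\end{lemma}

\begin{proof}
Let $D\in M^*$ be dense and open, and let $r\le q$ be in $D$. We must produce $s\in D\cap M^*$ compatible with $r$.

Put $\delta=\delta_M$ and $L=\lev(\M_r)\cap\delta$. Let $\delta=\delta_0<\dots<\delta_{l-1}$ be the remaining levels of $\M_r$. By (M2), we can choose $M=M_0\in M_1\in\dots\in M_{l-1}$ in $\M_r$ with $\delta_{M_i}=\delta_i$. Set
\[
F_i=\pi_{\delta_i}(X_r),\qquad e_i=(\delta_i,\Gamma(M_i),F_i).
\]
Let $\sigma\in T^{(n)}$ be a tuple of height $\delta$ listing $F_0$ without repetitions; possibly $n=0$. Fix $\xi<\delta$ which is greater than the elements of $L$ and the heights of the nodes of $X_r\cap M$, and is such that the nodes $\sigma(i)\up\xi$, $i<n$, are distinct. Finally, let
\[
a=\{\Psi_{M',M}(N):N,M'\in\M_r,\ \delta_{M'}=\delta,\ N\in M'\}.
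\]
This is a finite subset of $\E\cap M$, so $a\in M$. Its members represent exactly the isomorphism types of the models of $\M_r$ whose levels are in $L$.

Let $W$ be the set of all sequences of marks $((\gamma_i,\Gamma_i,F_i'):i<l)$, with $\xi<\gamma_0<\dots<\gamma_{l-1}$, for which there is $s\in D$ such that:
\begin{enumerate}
\item[(a)] $\lev(\M_s)=L\cup\{\gamma_0,\dots,\gamma_{l-1}\}$, and each model of $\M_s$ with level in $L$ is isomorphic to a member of $a$;
\item[(b)] $a$ is an element of some model of $\M_s$ of level $\gamma_0$;
\item[(c)] for each $i<l$, we have $\pi_{\gamma_i}(X_s)=F_i'$, and $\Gamma(N)=\Gamma_i$ for the models $N\in\M_s$ of level $\gamma_i$;
\item[(d)] $X_s\cap T_{<\gamma_0}=X_r\cap M$.
\end{enumerate}
The condition $r$ shows that $(e_0,\dots,e_{l-1})\in W$. The parameters of this definition are in $M^*$, and $W\in H(\omega_2)$ by $\CH$. Hence $W\in M$.

Put $W_l=W$. Given $W_{i+1}$, let
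\[
S_v=\{e:v\conc e\in W_{i+1}\}
\]
for each sequence $v$ of $i$ marks, and let $W_i$ be the set of those $v$ for which $S_v$ is large. Each $W_i$ belongs to $M$.

\begin{cla}
$(e_0,\dots,e_{i-1})\in W_i$ for every $i\le l$. In particular, $e_0\in S_\emptyset$.
\end{cla}

\begin{proof}
We use downward induction, the case $i=l$ being known. Let $i<l$ and $v=(e_0,\dots,e_{i-1})$. We have $W_{i+1}\in M\subseteq M_i$. Also $v\in M_i$, because $M_j\in M_i$ and $F_j\subseteq M_i$ for $j<i$. So $S_v\in M_i$. By the induction hypothesis, $S_v$ contains $e_i$, which $M_i$ realizes. By Lemma~\ref{reflect}(1), $S_v$ is large.
\end{proof}

We first decide where the new nodes of $s$ will branch away from $\sigma$. For $\rho\in T^{(n)}$ let
\[
S[\rho]=\{(\gamma,\Gamma,F)\in S_\emptyset:\gamma\ge\Ht(\rho)\text{ and }\pi_{\Ht(\rho)}(F)=\ran(\rho)\}.
\]
Let $H$ be the set of all $\rho\ge\sigma\up\xi$ such that $S[\rho]$ is large. Then $H\in M$. If $\xi\le\eta<\delta$, then $e_0\in S[\sigma\up\eta]\in M$, so $\sigma\up\eta\in H$ by Lemma~\ref{reflect}(1). Since $M$ does not reject $\sigma$, Lemma~\ref{split} gives $\rho\in H\cap M$ with $\rho\sim\sigma$.

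Next we choose marks $e_i'=(\gamma_i,\Gamma_i,F_i')\in M$, for $i<l$, such that $e_0'\in S[\rho]$, $(e_0',\dots,e_i')\in W_{i+1}$, and
\begin{equation}\label{joint}
F_i'\cup\pi_{\gamma_i}(F_0)\in\Gamma_i.
\end{equation}
For $i=0$, apply Lemma~\ref{reflect}(2) to $F_0$ and $S[\rho]$. For $i>0$, apply it to $F_0$ and $S_{(e_0',\dots,e_{i-1}')}$. In each case the set of marks is large and belongs to $M$. By elementarity, there is $s\in D\cap M^*$ witnessing that $(e_0',\dots,e_{l-1}')\in W$. Note that $X_s$ and $\M_s$ are included in $M$.

Define $u=(X_u,\M_u)$ by $X_u=X_r\cup X_s$ and
\[
\M_u=\M_r\cup\{\Psi_{M,M'}(N):N\in\M_s,\ M'\in\M_r,\ \delta_{M'}=\delta\}.
\]
Taking $M'=M$, we see that $\M_s\subseteq\M_u$. So it only remains to check that $u$ is a condition.

\smallskip
\emph{$X_u$ is a clique.} By (d), it suffices to consider $x\in X_r\setminus M$ and $y\in X_s$ with $\Ht(y)\ge\gamma_0$. Then $x\ge\sigma(i)$ for some $i$. By (c) and since $e_0'\in S[\rho]$, we have $y\ge\rho(j)$ for some $j$. If $i=j$, then $x\rel y$ because $\sigma\sim\rho$. If $i\ne j$, take $x'\in X_r$ with $x'\ge\sigma(j)$. Since $x\rel x'$, the distinct nodes $\sigma(i)\up\xi$ and $\sigma(j)\up\xi$ are related. As $y\ge\rho(j)\ge\sigma(j)\up\xi$, we again get $x\rel y$.

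\smallskip
\emph{$\M_u$ is a matrix.} Property (M1) follows from (a) and Fact~\ref{iso}(2). For (M2), let $N\in\M_u$ and $\delta_N<\gamma\in\lev(\M_u)$.

Suppose first that $N=\Psi_{M,M'}(N_0)$ with $N_0\in\M_s$. If $\gamma<\delta$, then $\gamma\in\lev(\M_s)$, and we apply $\Psi_{M,M'}$ to a model of $\M_s$ of level $\gamma$ containing $N_0$. If $\gamma\ge\delta$, we use $N\in M'$ and (M2) for $\M_r$.

Suppose now that $N\in\M_r$. Only the case $\gamma=\gamma_i$ is new, and then $\delta_N\in L$. Take $M'\in\M_r$ of level $\delta$ with $N\in M'$. By (b) and (M2) for $\M_s$, some $N'\in\M_s$ of level $\gamma_i$ contains $a$, and hence contains $\Psi_{M',M}(N)$. Then $N\in\Psi_{M,M'}(N')\in\M_u$.

\smallskip
\emph{Requirement {\rm(3)} holds.} The sets $X_r$ and $X_s$ have the same nodes below level $\xi$, and $\pi_\xi(X_s)=\ran(\sigma\up\xi)=\pi_\xi(X_r)$. Moreover $X_s\subseteq T_{<\delta}$. Therefore
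\[
\pi_\gamma(X_u)=
\begin{cases}
\pi_\gamma(X_r)&\text{if }\gamma\in\lev(\M_r),\\
F_i'\cup\pi_{\gamma_i}(F_0)&\text{if }\gamma=\gamma_i.
\end{cases}
\]
At the levels of the first kind we use that $r$ is a condition. At the others we use (c) and \eqref{joint}. Thus $u$ is a common extension of $r$ and $s$.
\end{proof}

\begin{teo}\label{proper}
The poset $\partial(R)$ is proper and has the $\aleph_2$-p.i.c. The same is true of its restriction below any condition.
\end{teo}

\begin{proof}
All conditions constructed below extend the given condition $p$, so the argument applies equally to the restrictions.

Let $M^*$ be suitable, $M=M^*\cap H(\omega_2)$ and $p\in\partial(R)\cap M^*$. Since $\pi_{\delta_M}(X_p)=\emptyset\in\Gamma(M)$, the pair $(X_p,\M_p\cup\{M\})$ is a condition. It is generic by Lemma~\ref{generic}. This proves properness.

Now let $M_0^*$, $M_1^*$, $h$ and $p$ be as in Definition~\ref{pic}. Both models contain the $\lhd$-least choice of $T,R,\I$ giving rise to our poset. So we may assume that they are suitable and that $h(\A)=\A$. Then $h$ restricts to an isomorphism between $M_0=M_0^*\cap H(\omega_2)$ and $M_1=M_1^*\cap H(\omega_2)$. Let $\delta$ be their common level. For $r\in\partial(R)\cap M_0^*$ we have $h(r)=(X_r,h[\M_r])$. By Fact~\ref{iso},
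\[
q=\bigl(X_p,\ \M_p\cup h[\M_p]\cup\{M_0,M_1\}\bigr)
\]
is a condition. It extends $p$ and $h(p)$, and it is generic for both models by Lemma~\ref{generic}.

It remains to see that $q$ forces $r\in\dot G$ iff $h(r)\in\dot G$, for $r\in\partial(R)\cap M_0^*$. By symmetry, it suffices to show that every $u\le q,r$ is compatible with $h(r)$. The models of $\M_u$ of level less than $\delta$ form a matrix $\N\supseteq\M_r$. By (M1), (M2) and Fact~\ref{iso}(2), each member of $\N$ is isomorphic to a member of $\E\cap M_0$. So the finite set of isomorphism types occurring in $\N$ is represented by an element of $M_0^*$. By elementarity, there is a matrix $\N'\in M_0^*$ which includes $\M_r$ and has exactly the same isomorphism types as $\N$. Then $h[\N']$ is a matrix with these same types, and hence with the same levels, and its members belong to $M_1\in\M_u$. It follows that $(X_u,\M_u\cup h[\N'])$ is a condition. It extends both $u$ and $h(r)$.
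\end{proof}

\section{The main theorem}

We first put together the two forcings constructed so far.

\begin{prop}\label{onestep}
Assume $\CH$. Let $R$ be a tree graph on a special A-tree $T$. There is a proper poset with the $\aleph_2$-p.i.c., of size at most $2^{\aleph_1}$, which forces that either $R$ has an uncountable clique or $T$ is a countable union of independent sets.
\end{prop}

\begin{proof}
We use the notation of \S2 and \S3. If $T^{(1)}\in\I$, apply Lemma~\ref{ccc} and Fact~\ref{iteration}(1).

Suppose that $T^{(1)}\notin\I$. Let $S$ be the set of all marks $(\delta_M,\Gamma(M),\emptyset)$, where $M=M^*\cap H(\omega_2)$ for some suitable $M^*$. Clearly $S$ is large, so $Z_1(S)\ne T^{(1)}$ by Lemma~\ref{mainlemma}. Hence there are such $M^*$ and $M$, and a node $t\in T_{\delta_M}$, with $\{t\}\in\Gamma(M)$. Then $q=(\{t\},\{M\})$ is a condition in $\partial(R)$, and it is $(M^*,\partial(R))$-generic by Lemma~\ref{generic}.

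Let $G$ be a generic filter containing $q$. The set $X_G=\bigcup_{p\in G}X_p$ is a clique and belongs to $M^*[G]$. If it were countable, it would be included in $M^*[G]\cap T=M^*\cap T$. But $t\in X_G\setminus M^*$. So $X_G$ is uncountable, and by Theorem~\ref{proper} the restriction of $\partial(R)$ below $q$ is as required.
\end{proof}

\begin{teo}\label{main}
Assume $\CH$ and $2^{\aleph_1}=\aleph_2$. There is a proper $\aleph_2$-c.c.\ poset which forces the following.
\begin{enumerate}
\item $\MA$ holds and $2^{\aleph_0}=\aleph_2$.
\item $\CAT^+$ holds, and hence so does $\CAT$.
\item For every set $X$ of $\aleph_1$ reals and every Countryman line $C$, the orders $X$, $\omega_1$, $\omega_1^*$, $C$, $C^*$ form a basis for the uncountable linear orders.
\end{enumerate}
\end{teo}

\begin{proof}
We define a countable support iteration $(\mathcal P_\alpha,\dot{\mathcal Q}_\beta:\alpha\le\omega_2,\beta<\omega_2)$. At stage $\alpha$, a bookkeeping function provides a $\mathcal P_\alpha$-name for a subset of $\omega_1$. We act if, in $V^{\mathcal P_\alpha}$, this set codes one of the following:
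\begin{enumerate}
\item[(i)] a c.c.c.\ poset of size at most $\aleph_1$ and $\aleph_1$ dense subsets of it;
\item[(ii)] two $\aleph_1$-dense sets of reals;
\item[(iii)] two normal A-trees;
\item[(iv)] an A-tree, a partition of it into countably many antichains, and a tree graph on it.
\end{enumerate}
In these cases $\dot{\mathcal Q}_\alpha$ is, respectively, the given poset, the poset of Fact~\ref{known}(1), that of Fact~\ref{known}(2), or that of Proposition~\ref{onestep}. Otherwise $\dot{\mathcal Q}_\alpha$ is trivial.

By induction on $\alpha<\omega_2$, the poset $\mathcal P_\alpha$ is proper and $\aleph_2$-c.c., has a dense subset of size at most $\aleph_2$, and forces $\CH$ and $2^{\aleph_1}=\aleph_2$. Indeed, if this holds at $\alpha$, then $\dot{\mathcal Q}_\alpha$ is defined and is forced to be a proper poset of size at most $\aleph_2$ with the $\aleph_2$-p.i.c. Properness, the chain condition and $\CH$ then come from Fact~\ref{iteration}, and the rest follows by counting nice names, using $\aleph_2^{\aleph_1}=\aleph_2$. Likewise, $\mathcal P_{\omega_2}$ is proper and $\aleph_2$-c.c., and forces $2^{\aleph_1}=\aleph_2$.

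By the chain condition, every subset of $\omega_1$ in the final model belongs to an intermediate model. The usual bookkeeping therefore ensures that each such set is considered at some stage. If it codes an object of type (i)--(iv) in the final model, then it does so at that stage as well, since $\omega_1$ is preserved. The filter, isomorphism, club isomorphism, uncountable clique or countable partition added at that stage keeps its properties in the final model.

It follows that in the final model $\MA$ holds, any two $\aleph_1$-dense sets of reals are isomorphic, and any two normal A-trees are club isomorphic. This gives (1). By Fact~\ref{known}(3), all A-trees in that model are special, so the stages of type (iv) give (2). Finally, (3) follows from Proposition~\ref{reduction}.
\end{proof}

Recall from \cite{KLMV} that an A-tree is \emph{saturated} if every family of uncountable downward closed subsets of it with pairwise countable intersections has size at most $\aleph_1$. The principle $\varphi$ implies that every A-tree is saturated.

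\begin{cor}
If $\ZFC$ is consistent, then so is $\ZFC$ together with the existence of a five element basis for the uncountable linear orders. One can require in addition that there be a Kurepa tree and an A-tree which is not saturated.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} over the constructible universe, in which there is a Kurepa tree $U$. Cardinals are preserved, so $U$ is still a Kurepa tree in the extension. The last assertion follows by an observation of Baumgartner and Todorcevic (see \cite{Ba85}). If $T$ is an A-tree, then so is the levelwise product $T\otimes U$, and the sets $T\otimes b$, for $b$ a cofinal branch of $U$, have pairwise countable intersections.
\end{proof}

\begin{remark}
Proposition~\ref{onestep} also gives another proof of the theorem of Krueger and Moore \cite{KM} that $\BPFA$ implies the five element basis theorem, that is, that $\varphi$ can be omitted from the main theorem of \cite{VV}. Under $\BPFA$ every A-tree $T$ is special. Given a tree graph $R$ on $T$, collapse the continuum to $\aleph_1$ with countable conditions, and then apply the proposition. The composite forcing is proper and the conclusion is $\Sigma_1$ in $T$, $R$ and $\omega_1$, so $\CAT^+$ holds. The other hypotheses of Proposition~\ref{reduction} follow from $\BPFA$ in the same way.
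\end{remark}

\begin{remark}
The continuum is $\aleph_2$ in our model, and both the use of $\CH$ in \S3 and the countable support iteration tie the method to this value. We do not know whether the five element basis theorem is consistent with $2^{\aleph_0}>\aleph_2$.
\end{remark}

\end{document}
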